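\documentclass[oneside,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem*{q}{Question}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{step}{Step}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\Q}{\mathbb Q}
\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\n}{\mathfrak n}
\newcommand{\m}{\mathfrak m}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\begin{document}
\title{Diffeomorphisms commuting with Anosov diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We prove that a $C^r$, $r>1$, action of $\Z^k$ on an infranilmanifold
is totally Anosov as soon as it has one Anosov element. In fact, an
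element is Anosov if and only if its linearization is hyperbolic. Rank
one factors are allowed. This answers a question of R.~Spatzier on
infranilmanifolds. The conclusion was known for $C^\infty$ actions
without rank one factors by the work of F.~Rodriguez Hertz and Z.~Wang.
\end{abstract}
\maketitle

\section{Introduction}

Let $\alpha$ be an action of $\Z^k$ by diffeomorphisms of a closed
connected manifold $M$. The action is \emph{Anosov} if one of its
elements is an Anosov diffeomorphism. It is \emph{totally Anosov} if
the directions of its Anosov elements are dense in the unit sphere
of~$\R^k$.

\begin{q}
Is every Anosov action of $\Z^k$ totally Anosov?
\end{q}

This question is raised by R.~Spatzier in~\cite[Section 2.4, C]{S}. It
matters because the basic objects of rigidity theory, the coarse
Lyapunov distributions, are obtained by intersecting stable bundles of
many Anosov elements. For this reason an abundance of such elements is
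a standing hypothesis in much of the subject, for instance
in~\cite{FKS}. For actions of $\R^k$ the answer is negative, as shown
by K.~Vinhage~\cite{V}.

We say that $\alpha$ is \emph{of infranil type} if it has an Anosov
element that is topologically conjugate to a hyperbolic affine map of
an infranilmanifold. By the theorem of Franks and
Manning~\cite{Fr,Man}, every Anosov action on an infranilmanifold is of
this type. The Anosov--Smale conjecture predicts that every Anosov
action is. After passing to a finite cover and a subgroup of finite
index, such an action is topologically conjugate to an action $\rho$ by
automorphisms of a nilmanifold, its \emph{linearization}. The
logarithms of the moduli of the joint eigenvalues of $\rho$ extend to
linear functionals $\chi$ on $\R^k$. Their kernels are the
\emph{walls}, and the components of the complement of the walls are the
\emph{Weyl chambers}. A vector is \emph{hyperbolic} if it lies on no
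wall. A \emph{rank one factor} is a nontrivial quotient torus on which
a finite index subgroup acts through a cyclic group.

The best previous result is due to F.~Rodriguez Hertz and
Z.~Wang~\cite{RHW}, following~\cite{RH} and~\cite{FKS}. They proved
that a $C^\infty$ Anosov action on an infranilmanifold, whose
linearization has no rank one factor, is smoothly conjugate to the
linearization. Their main step is to find an Anosov element in every
chamber. They do it by showing that certain components of the
conjugacy are smooth along stable leaves. When there are rank one
factors the conjugacy need not be differentiable, as products of
nonlinear Anosov diffeomorphisms show. See~\cite{DZ} for recent work
on perturbations of actions with such factors.

We give a positive answer for all actions of infranil type.

\begin{theorem}\label{main}
Let $\alpha$ be a $C^r$, $r>1$, Anosov action of $\Z^k$ of infranil
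type, and let $v\in\Z^k$. Then $\alpha(v)$ is Anosov if and only if $v$
is hyperbolic. In particular, $\alpha$ is totally Anosov.
\end{theorem}

\begin{cor}\label{commute}
Let $f$ and $g$ be commuting $C^r$, $r>1$, diffeomorphisms of an
infranilmanifold. If $f$ is Anosov and $g$ is homotopic to an Anosov
diffeomorphism, then $g$ is Anosov.
\end{cor}

\begin{cor}\label{coarse}
In the setting of Theorem~\ref{main} there is an invariant H\"older
splitting $TM=\bigoplus E^\chi$, with one summand for each class of
positively proportional functionals of $\rho$. The element $\alpha(v)$
uniformly contracts $E^\chi$ if $\chi(v)<0$ and uniformly expands it if
$\chi(v)>0$. If $\chi(v)=0$, then the growth on $E^\chi$ is uniformly
subexponential in both time directions.
\end{cor}

\begin{remark}
The Anosov element cannot be replaced by a H\"older conjugacy to a
linear action. A.~Gogolev~\cite{G} constructed a $C^{1+Lip}$
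diffeomorphism $g$ of $\mathbb T^2$ which is H\"older conjugate to a
linear Anosov map $A$, but has a heteroclinic tangency. The action
$(i,j)\mapsto g^i\times A^j$ is H\"older conjugate to a linear totally
Anosov action, and none of its elements is Anosov. We also note that we
do not settle the Question for actions that are not of infranil type,
should there be any.
\end{remark}

A tangency is the only thing that we have to rule out. Periodic orbits
have the correct exponents, but a tangency might make the norm of an
exterior power of the derivative exponentially small on some orbit
segment. We look for such a segment in the direction of a wall. There
the relevant exponent is zero at all periodic points. So the segment
can be closed up at a subexponential cost, even if the closing takes
much longer than the segment itself. The resulting periodic orbit has a
negative exponent, which is a contradiction.

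The idea that constant periodic exponents force a dominated splitting
is due to J.~DeWitt and A.~Gogolev~\cite{DG}, who work over a uniformly
hyperbolic base. The dynamics along a wall is not hyperbolic. Over a
rank one factor it is not even ergodic, and it may be unipotent. Most
of our work goes into these cases.

Section 2 compares the periodic data of $\alpha$ and $\rho$. Section 3
provides the closing lemma. In Section 4 we prove a splitting theorem
for linear cocycles, and in Section 5 we deduce the results stated
above.

\section{Periodic data versus linear data}

A diffeomorphism is Anosov together with its powers and its lifts to
finite covers. Hence, by the standard reduction (see~\cite{RHW}), we
may assume that there is a homeomorphism $h\colon M\to X=N/\Gamma$ onto
a nilmanifold such that
$$
h\circ\alpha(v)=\rho(v)\circ h,\qquad v\in\Z^k,
$$
where $\rho$ acts by automorphisms and has a hyperbolic element. The
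reduction rests on the fact that a homeomorphism commuting with a
hyperbolic automorphism is affine~\cite{W}. Both $h$ and $h^{-1}$ are
H\"older, since they conjugate two Anosov
diffeomorphisms~\cite[Theorem 19.1.2]{KH}. We may assume that $k\ge2$,
and we do not require actions to be faithful.

We write $L(v)$ for the automorphism of $N$, and of its Lie algebra
$\n$, that induces $\rho(v)$. The metric on $X$ comes from a right
invariant metric on $N$. A point is \emph{periodic} if its $\Z^k$-orbit
is finite. The fixed point set of a hyperbolic element is finite and
invariant. Thus the periodic points of the action are exactly those of
any one hyperbolic element.

Let $E\subset X\times\R^D$ be a H\"older subbundle, and let
$\A(v,x)\colon E_x\to E_{\rho(v)x}$ be a H\"older linear cocycle over
$\rho$. We view $\A(v,x)$ as a $D\times D$ matrix that vanishes on
$E_x^\perp$. For some $\theta>0$ and all $v\ne0$ we have
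\begin{equation}\label{holder}
\|\A(v,x)\|\le e^{C|v|},\qquad
\|\A(v,x)-\A(v,y)\|\le e^{C|v|}\dist(x,y)^\theta.
\end{equation}
The main example is $D\alpha$, or its restriction to an invariant
H\"older subbundle, carried to $X$ by $h$.

At a periodic point $p$, the maps $\A(v,p)$ with $v$ in the stabilizer
of $p$ commute. The logarithms of the moduli of their joint eigenvalues
extend to linear functionals $\ell$ on $\R^k$. We call them the
\emph{functionals of $\A$ at $p$} and count them with multiplicity.
Each of them has a \emph{Lyapunov subspace} in $E_p$. They do not change
if we pass to a finite index subgroup, and by~\eqref{holder} they are
bounded uniformly in $p$. Hence
$$
\Lambda_\A(v)=\sup\{\ell(v):\ \ell\text{ is a functional of }\A
\text{ at a periodic point}\}
$$
is a positively homogeneous Lipschitz function on $\R^k$.

\begin{theorem}[{\cite[Theorem 1.3]{K}}]\label{kalinin}
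Consider a H\"older linear cocycle over a transitive Anosov
diffeomorphism. Suppose that all Lyapunov exponents at all periodic
points are at most $\lambda$. Then for every $\eps>0$ the $n$-th
iterate of the cocycle has norm at most
$C_\eps e^{(\lambda+\eps)n}$, $n\ge0$.
\end{theorem}

As remarked in~\cite{K}, the bundle does not have to be trivial.

\begin{lemma}\label{growth}
For every $\eps>0$ there is $C_\eps$ such that
$\|\A(v,x)\|\le C_\eps e^{\Lambda_\A(v)+\eps|v|}$ for all $v\in\Z^k$
and $x\in X$.
\end{lemma}

\begin{proof}
Choose finitely many hyperbolic integer vectors whose directions are
$\delta$-dense. Every $v$ has the form $ng+v'$, where $g$ is one of
them, $n\ge0$ and $|v'|\le\delta|v|+C_\delta$. Apply
Theorem~\ref{kalinin} to $ng$ and~\eqref{holder} to $v'$. The claim
follows for small $\delta$, because $\Lambda_\A$ is Lipschitz.
\end{proof}

The next statement is the periodic version of the correspondence
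between Lyapunov functionals that is used in~\cite{FKS,RHW}. We include
a proof.

\begin{prop}\label{periodic}
There is $c>0$ such that every functional of $D\alpha$ at every
periodic point has the form $s\chi$, where $\chi$ is a functional of
$\rho$ and $s\ge c$. Every open ray in the dual of $\R^k$ contains as
many functionals of $D\alpha$ at this point as it contains functionals
of $\rho$.
\end{prop}

\begin{proof}
Let $\ell$ be a functional at $p$, put $\bar p=h^{-1}(p)$, and let
$\vartheta$ be a H\"older exponent of $h^{-1}$. Take a hyperbolic $v$
that fixes $p$, and numbers $\beta>|\ell(v)|$ and
$0<\gamma<\min_\chi|\chi(v)|$.

Consider the generalized eigenspaces of $D_{\bar p}\alpha(v)$ for the
eigenvalues $\mu$ with $|\log|\mu||\le|\ell(v)|$. Their sum is tangent
to a locally invariant $C^1$ manifold of positive
dimension~\cite{HPS}. Let $x$ be a point of this manifold at a small
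distance $\delta$ from $\bar p$. Then $\alpha(jv)x$ stays in a fixed
small neighborhood of $\bar p$ for
$|j|\le R=\beta^{-1}\log(1/\delta)-C$. The corresponding orbit of
$h(x)$ stays close to $p$, which forces
$\dist(h(x),p)\le Ce^{-\gamma R}$. Therefore
$\delta\le C\delta^{\vartheta\gamma/\beta}$. Letting $\delta\to0$ we get
$\beta\ge\vartheta\gamma$. By homogeneity and continuity,
$$
|\ell(v)|\ge\vartheta\min_\chi|\chi(v)|\qquad\text{for all }v\in\R^k.
$$
So $\ker\ell$ is a wall and $\ell=s\chi$ for some $\chi$. Evaluating at
a fixed hyperbolic vector, we see that $|s|$ is bounded below
independently of $p$.

Now let $v$ and $v'$ be hyperbolic vectors that fix $p$. The local
stable manifold of $\alpha(v)$ at $\bar p$ is invariant, as a germ,
under $\alpha(v')$. Its intersection with the local stable manifold of
$\alpha(v')$ is therefore a manifold. The dimension of the intersection
is the number of functionals that are negative at both $v$ and $v'$.
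Since $h$ preserves this dimension, the number is the same for
$D\alpha$ and for $\rho$. This includes the case $v=v'$.

Take $v$ and $v'$ in chambers separated by a single wall. Subtracting
the count for $(v,v')$ from the count for $(v,v)$ gives the number of
functionals that vanish on this wall and are negative at $v$. This
proves the second claim. It also shows that $\chi$ can be chosen so
that $s>0$.
\end{proof}

\section{Closing orbits along a wall}

In this section and the next one, $\rho$ is any action of $\Z^2$ by
automorphisms of a nilmanifold $X=N/\Gamma$ that has a hyperbolic
element $a$.

Let $H\subset N$ be a connected rational invariant normal subgroup. The
fibers of $X\to N/H\Gamma$ are the orbits of $H$. The fiber over a
periodic point contains a periodic point, because a hyperbolic affine
map of a nilmanifold has a fixed point. With this base point, the fiber
is a nilmanifold on which a finite index subgroup of $\Z^2$ acts by the
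automorphisms $L(v)|_H$. Everything below applies to such fibers, once
integer vectors are replaced by suitable positive multiples.

Refine the lower central series of $N$ to a chain of connected rational
invariant subgroups whose successive quotients are irreducible over
$\Q$. We call these quotients \emph{layers}. They present $X$ as a
tower of principal torus bundles. A layer is \emph{neutral} for
$w\in\R^2$ if all its functionals vanish at $w$.

\begin{definition}
A nonzero vector $w\in\R^2$ is \emph{closable} if for every $K>0$ there
is $K'\ge1$ with the following property. For every $\eps>0$ and all
large $n$ there is a hyperbolic $g\in\Z^2$ such that
$|g-K'nw|\le\eps n$ and the fixed points of $\rho(g)$ are
$e^{-Kn}$-dense in $X$.
\end{definition}

It is important that $K'$ does not depend on $\eps$. For related
properties of single toral automorphisms see~\cite{Li}.

An automorphism of $X$ is ergodic if and only if it has no root of
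unity as an eigenvalue on $\n/[\n,\n]$, see~\cite{P}. We need the
following result of A.~Gorodnik and R.~Spatzier.

\begin{theorem}[{\cite[Theorem 1.1]{GS}}]
Let $T$ be an ergodic automorphism of a nilmanifold. There are $C>0$
and $\tau<1$ such that for all Lipschitz functions $\phi_1,\phi_2$ and
all $n\ge0$,
$$
\Bigl|\int\phi_1\cdot(\phi_2\circ T^n)-\int\phi_1\int\phi_2\Bigr|
\le C\tau^n\|\phi_1\|_{Lip}\|\phi_2\|_{Lip}.
$$
\end{theorem}

Suppose that $w\in\Z^2$ and $\rho(w)$ is ergodic. Applying the theorem
to bump functions, we find $K_1$ with the following property. For all
$x,x'\in X$, all $\delta\le1/2$ and all integers
$P\ge K_1\log(1/\delta)$, there is $y\in X$ with
\begin{equation}\label{mixing}
\dist(y,x)\le\delta,\qquad \dist(\rho(Pw)y,x')\le\delta.
\end{equation}

\begin{lemma}\label{closing}
Let $w\in\R^2$ be nonzero.
\begin{enumerate}
\item If no layer is neutral for $w$, then $w$ is closable. In
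particular, hyperbolic vectors are closable.
\item If some layer is neutral for $w$, then $w$ is a positive multiple
of an integer vector.
\item If $w\in\Z^2$ and $\rho(w)$ is ergodic, then $w$ is closable.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Let $g$ be an integer vector nearest to $sw+Ra$. If $R$ is a large
constant and $s$ is large, then $|\chi(g)|\ge1$ for all $\chi$.

Let $V$ be a layer, of dimension $D$ and with lattice $\Delta$. The
functionals of $V$ add up to zero and do not all vanish at $w$. So one
of them is positive at $w$. Every eigenvalue $\mu$ of $L(g)$ satisfies
$|\mu-1|\ge\frac12\max(1,|\mu|)$. Hence
$|\det(L(g)-I)|_V|\ge c\,e^{cs}$ for some $c>0$. The fixed points of
$L(g)$ on $V/\Delta$ come from the lattice
$\Delta'=(L(g)-I)^{-1}\Delta$. By Minkowski's theorem there is a
nonzero $\xi\in\Delta'$ with $|\xi|\le Ce^{-cs/D}$.

Since $V$ is irreducible, the $\Q$-algebra generated by the maps
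$L(v)|_V$ is a field of degree $D$. Fix a basis
$\omega_1,\dots,\omega_D$ of this field that consists of such maps. The
vectors $\omega_i\xi$ belong to $\Delta'$, are linearly independent,
and have length at most $C|\xi|$. Thus $\Delta'$ is
$Ce^{-cs/D}$-dense in $V$.

Now go up the tower of torus bundles. In the fiber over a fixed point,
$\rho(g)$ is an affine map of $V/\Delta$ whose fixed points form a
coset of $\Delta'/\Delta$. By induction, the fixed points of $\rho(g)$
are $Ce^{-c's}$-dense in $X$ for some $c'>0$. Take $s=K'n$ with
$K'>K/c'$.

\smallskip
(2) Consider the linear map on $\R^2$ whose coordinates are the
functionals of the neutral layer. It vanishes at $w$ and not at $a$, so
it has rank one. The image of $\Z^2$ is discrete, because only finitely
many monic integer polynomials of a given degree have all their roots
in a given disk. Hence the image is cyclic, and the kernel $\R w$
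contains a nonzero integer vector.

\smallskip
(3) Choose $C_0$ so that $\|L(ma)\|\le e^{C_0n}$ for $0\le m\le n$. Put
$\delta=e^{-(K+C_0+1)n}$ and fix a positive integer
$K'\ge K_1(K+C_0+1)$. Given $\eps$, let
$$
g=K'nw+ma,\qquad m=\lfloor\eps'n\rfloor.
$$
Here $\eps'\le\min(1,\eps/|a|)$ is a positive number such that
$K'w+\eps'a$ is hyperbolic. For large $n$ the vector $g$ lies in a
fixed chamber, and $|\chi(g)|\ge cn$ for all $\chi$. Let
$\n=\n^s\oplus\n^u$ be the hyperbolic splitting for this chamber and
let $A=L(g)$. Jordan blocks contribute only polynomial factors, so for
large $n$
\begin{equation}\label{half}
\|A|_{\n^s}\|\le1/2,\qquad\|A^{-1}|_{\n^u}\|\le1/2.
\end{equation}

Given $x$, apply~\eqref{mixing} with $P=K'n$ and $x'=\rho(-ma)x$. We get
$y$ such that $\dist(y,x)\le\delta$ and $\rho(g)y=\exp(Z)y$, where
$|Z|\le Ce^{C_0n}\delta$. For $S\in\n^s$ and $U\in\n^u$, the point
$\exp(A^{-1}U)\exp(S)y$ is fixed by $\rho(g)$ provided that
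$$
\exp(-AS)\exp(-U)\exp(A^{-1}U)\exp(S)=\exp(Z).
$$
The logarithm of the left side is a map of $(S,U)$ with linear part
$(S-AS)-(U-A^{-1}U)$. By~\eqref{half}, the inverse of the linear part
and the second derivatives on the unit ball are bounded independently
of $n$. The inverse function theorem gives a solution with
$|S|+|U|\le C|Z|$. For large $n$ the resulting fixed point is within
$e^{-Kn}$ of $x$.
\end{proof}

\section{Cocycles split at a wall}

Fix a nonzero $t\in\R^2$. Let $\A$ be a H\"older linear cocycle over
$\rho$ on a bundle $E$. We make the following assumption.

\medskip
\noindent{\bfseries (H)} {\itshape There are an integer $d$ and a
finite set $\Phi$ of linear functionals, all negative at $t$, with the
following property. At every periodic point exactly $d$ functionals of
$\A$ vanish at $t$, and each of the others has the form $s\phi$ with
$\phi\in\Phi$ and $s\ge1$.}

\begin{theorem}\label{split}
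Assume {\upshape(H)}. Then there is an invariant H\"older splitting
$E=E'\oplus E''$ such that, at every periodic point, $E'$ is the sum of
the Lyapunov subspaces of the functionals that vanish at $t$ and $E''$
is the sum of the other Lyapunov subspaces.
\end{theorem}

When the conclusion holds we say that $\A$ \emph{splits}. We may assume
that $0<d<\operatorname{rank}E$. Denote by $J_p$ the sum of the $d$
functionals at $p$ that vanish at $t$, and by $J''_p$ the sum of the
others. Since the functionals are uniformly bounded, there are
$\kappa>0$ and an open cone $\mathcal K\ni t$ such that
\begin{equation}\label{gap}
\ell'(w)-\ell''(w)\ge\kappa|w|,\qquad w\in\mathcal K,
\end{equation}
whenever $\ell'$ and $\ell''$ are functionals at the same periodic
point with $\ell'(t)=0$ and $\ell''(t)\ne0$. If $\psi(v,x)$ is a real
additive H\"older cocycle, then $\psi_p$ denotes the functional of
$e^\psi$ at $p$.

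The proof consists of four steps.

\begin{step}
Let $w\in\mathcal K$ be closable. Suppose that there is a real H\"older
cocycle $\psi$ with $\psi_p(w)=J_p(w)$ for all periodic $p$. Then $\A$
splits.
\end{step}

\begin{step}
If $t\in\Z^2$ and $\rho(t)$ is ergodic, then $\A$ splits and $J_p$ does
not depend on $p$.
\end{step}

\begin{step}
If $t\in\Z^2$ and $L(t)$ is unipotent, then $\A$ splits.
\end{step}

\begin{step}
The cocycle $\A$ splits for every $t$.
\end{step}

We use the following criterion, in which
$\sigma_1\ge\sigma_2\ge\cdots$ are the singular values.

\begin{theorem}[\cite{BG}]\label{bg}
Let $F$ be an automorphism of a vector bundle over a homeomorphism of a
compact space. Suppose that
$\sigma_{d+1}(F^n)/\sigma_d(F^n)\le C\tau^n$ in all fibers, where
$\tau<1$. Then $F$ has a dominated splitting of index $d$, that is, one
whose dominating bundle has dimension $d$.
\end{theorem}

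Recall that a dominated splitting of a given index is unique. Hence it
is preserved by the bundle automorphisms that commute with $F$. A
dominated splitting over a compact invariant set extends continuously
to the maximal invariant subset of a small neighborhood. It is H\"older
if the cocycle is H\"older and the base map is bi-Lipschitz; see, for
example, \cite[Appendix A]{BPS}.

\begin{proof}[Proof of Step 1]
Let $\B=e^{-\psi}\wedge^d\A$. By~\eqref{gap}, at every periodic point
one functional of $\B$ vanishes at $w$ and all the others are at most
$-\kappa|w|$ there. Thus
$$
\Lambda_\B(w)=0,\qquad\Lambda_{\wedge^2\B}(w)\le-\kappa|w|.
$$
Let $v_n$ be an integer vector nearest to $nw$. We claim that for every
$\eta>0$ and all large $n$,
\begin{equation}\label{lower}
\|\B(v_n,x)\|\ge e^{-\eta n}\qquad\text{for all }x\in X.
\end{equation}

By~\eqref{holder} there is $K$ such that $\dist(x,y)\le e^{-Kn}$
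implies $\|\B(v_n,x)-\B(v_n,y)\|\le e^{-\eta n}$. Take the
corresponding $K'$, a small $\eps$ and a large $n$. Let $g$ be as in
the definition of a closable vector. If~\eqref{lower} fails at $x$,
then there is a fixed point $y$ of $\rho(g)$ with
$\|\B(v_n,y)\|\le2e^{-\eta n}$. The vector $g-v_n$ is within $\eps n+1$
of $(K'-1)nw$, where $\Lambda_\B$ vanishes. By Lemma~\ref{growth},
$$
\|\B(g,y)\|\le\|\B(g-v_n,\rho(v_n)y)\|\,\|\B(v_n,y)\|
\le C_\eps e^{(C\eps-\eta)n},
$$
where $C$ does not depend on $\eps$. On the other hand, $y$ is
periodic, so one functional of $\B$ at $y$ vanishes at $w$. Its value
at $g$ is at least $-C\eps n$. Hence the spectral radius of $\B(g,y)$
is at least $e^{-C\eps n}$. For $\eps<\eta/2C$ and large $n$ the two
bounds are incompatible. This proves~\eqref{lower}.

Combine~\eqref{lower}, for a small $\eta$, with Lemma~\ref{growth} for
$\wedge^2\B$. We obtain
$$
\frac{\sigma_{d+1}(\A(v_n,x))}{\sigma_d(\A(v_n,x))}
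=\frac{\|\wedge^2\B(v_n,x)\|}{\|\B(v_n,x)\|^2}
\le Ce^{-\kappa|w|n/2}.
$$
Now suspend $\rho$ and $\A$ to actions of $\R^2$ on
$(X\times\R^2)/\Z^2$ and on $(E\times\R^2)/\Z^2$. Up to uniformly
bounded factors, the element $nw$ acts on fibers by the maps
$\A(v_n,x)$. By Theorem~\ref{bg} the element $w$ has a dominated
splitting of index $d$, and this splitting is invariant under all of
$\R^2$. Its restriction to $X\times\{0\}$ is an invariant splitting of
$E$. It is dominated for the single element $v_n$ when $n$ is large, so
it is H\"older. By~\eqref{gap} it has the required form at periodic
points.
\end{proof}

\begin{proof}[Proof of Step 2]
The vector $t$ is closable by Lemma~\ref{closing}(3), and $J_p(t)=0$.
So Step 1 applies with $w=t$ and $\psi=0$. Consider the real H\"older
cocycle
$$
j(v,x)=\log\bigl|\det\A(v,x)|_{E'_x}\bigr|.
$$
Then $j_p=J_p$. Lemma~\ref{growth}, applied to $e^{j}$ and $e^{-j}$,
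shows that $j(Pt,x)=o(P)$ uniformly in $x$.

We finish with a version of the higher rank trick of~\cite{KS}. Let $p$
and $q$ be periodic, and let $b\in\Z^2$ fix both. Choose $K$ so large
that $e^{-Km}\max_{0\le i\le m}\|L(ib)\|\to0$ as $m\to\infty$.
By~\eqref{mixing} there are $x$ and $P=O(m)$ such that $x$ is
$e^{-Km}$-close to $p$ and $\rho(Pt)x$ is $e^{-Km}$-close to $q$. Then
$$
j(mb,x)=mJ_p(b)+o(m),\qquad j(mb,\rho(Pt)x)=mJ_q(b)+o(m).
$$
By the cocycle identity, the difference of the left sides is
$$
j(Pt,x)-j(Pt,\rho(mb)x)=o(m).
$$
Hence $J_p(b)=J_q(b)$. Such vectors $b$ span $\R^2$, so $J_p=J_q$.
\end{proof}

\begin{proof}[Proof of Step 3]
We argue by induction on $\dim X$. There is nothing to prove when $X$
is a point. Our goal is to show that $J''_p$ does not depend on $p$.

\medskip
{\bfseries The functional $J''_p$ takes finitely many values.} Let $p$
and $q$ be periodic. Take a hyperbolic $b$ and a positive multiple $t'$
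of $t$ that fix both points. Let $x$ lie on the unstable manifold of
$p$ and on the stable manifold of $q$ for $\rho(b)$. Put
$m=\lfloor\sqrt n\rfloor$ and $x_\pm=\rho(\pm mb)x$. The points $x_-$
and $x_+$ are $Ce^{-cm}$-close to $p$ and $q$, respectively. The powers
of $L(t')$ grow polynomially. Therefore
$$
\max_{0\le l\le n}\dist(\rho(lt')x_-,p)\to0,\qquad
\max_{0\le l\le n}\dist(\rho(lt')x_+,q)\to0.
$$

Let $B$ be an invertible matrix with spectral radius $e^\lambda$. A
product of $n$ matrices that are close enough to $B$ has norm between
$C^{-1}e^{(\lambda-\eps)n}$ and $Ce^{(\lambda+\eps)n}$. Indeed, the
upper bound holds in an adapted norm. The lower bound holds on an
invariant cone around the sum of the generalized eigenspaces of maximal
modulus. It follows that, for every $i$, the numbers
$\frac1n\log\|\wedge^i\A(nt',x_\pm)\|$ converge. The limits are the
logarithms of the spectral radii of $\wedge^i\A(t',q)$ and
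$\wedge^i\A(t',p)$, respectively. But
$$
\A(nt',x_+)\,\A(2mb,x_-)=\A(2mb,\rho(nt')x_-)\,\A(nt',x_-),
$$
and $m=o(n)$. So the two limits are equal for every $i$. This means
that the list of the numbers $\ell(t)$ is the same at $p$ and at $q$.

By (H), a functional with $\ell(t)\ne0$ is determined by the number
$\ell(t)$ and an element of $\Phi$. Thus only finitely many such
functionals occur at periodic points, and $J''_p$ takes finitely many
values.

\medskip
{\bfseries These values coincide.} The ideal $[\n,\n]+(L(t)-I)\n$ is
rational and invariant. It is proper because $L(t)$ is unipotent. It
defines an equivariant projection $\pi\colon X\to T$ onto a torus of
positive dimension, on which $t$ acts trivially. Let $U$ be the set of
$z\in T$ such that $\A(t,\cdot)$ has a dominated splitting of index $d$
over the compact $\rho(t)$-invariant set $\pi^{-1}(z)$. The set $U$ is
open and $\Z^2$-invariant. Over $\pi^{-1}(U)$ these splittings form a
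continuous invariant splitting $E'\oplus E''$.

If $z$ is periodic, then $\A$ splits over $\pi^{-1}(z)$ by the
induction hypothesis. Apply Lemma~\ref{growth} on this fiber, to
$\A|_{E''}$ in the direction $t$ and to $\A|_{E'}$ in the direction
$-t$. We see that the splitting is dominated for $t$. Hence $U$
contains all periodic points of $T$.

Let $p$, $q$ and $b$ be as above. Choose heteroclinic orbits of
$\rho(b)$ from $p$ to $q$ and from $q$ to $p$. Together with $p$ and
$q$ they form a compact set $Y$. We have $Y\subset\pi^{-1}(U)$, because
$\pi^{-1}(U)$ is open, invariant, and contains $p$ and $q$. The
function $\log|\det\A(b,x)|_{E''_x}|$ is continuous on $\pi^{-1}(U)$.
Its average over the $\rho(b)$-orbit of a periodic point $y$ is
$J''_y(b)$.

Fix $s\in[0,1]$. By the shadowing lemma there are periodic orbits of
$\rho(b)$, contained in smaller and smaller neighborhoods of $Y$, whose
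measures converge to $s\delta_p+(1-s)\delta_q$. So
$sJ''_p(b)+(1-s)J''_q(b)$ belongs to the finite set of the values
$J''_y(b)$. Since $s$ is arbitrary, $J''_p(b)=J''_q(b)$. The possible
vectors $b$ span $\R^2$. Hence $J''_p$ is a functional $J''$ that does
not depend on $p$.

\medskip
Finally, the real H\"older cocycle
$\psi(v,x)=\log|\det\A(v,x)|-J''(v)$ satisfies $\psi_p=J_p$. Apply
Step 1 with any hyperbolic $w\in\mathcal K$.
\end{proof}

\begin{proof}[Proof of Step 4]
If no layer is neutral for $t$, then $t$ is closable by
Lemma~\ref{closing}(1), and Step 1 applies with $w=t$ and $\psi=0$.
Otherwise, by Lemma~\ref{closing}(2), we may rescale $t$ so that
$t\in\Z^2$. After taking a further multiple, the only root of unity
that can be an eigenvalue of $L(t)$ is $1$.

Let $\n_0$ and $\m$ be the kernel and the image of
$(L(t)-I)^{\dim\n}$. They are rational and invariant, and
$\n=\n_0\oplus\m$. Eigenvalues multiply under the Lie bracket. So
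$\n_0$ is a subalgebra and $[\n_0,\m]\subset\m$. Consequently the
subalgebra $\n_1$ generated by $\m$ is a rational invariant ideal. Let
$N_0$ and $N_1$ be the corresponding subgroups, and put
$$
X_0=N_0\Gamma/\Gamma\subset X,\qquad
\pi\colon X\to Z=N/N_1\Gamma.
$$

The space $\n_1/[\n_1,\n_1]$ is a quotient of $\m$, so no eigenvalue of
$L(t)$ on it is a root of unity. Hence Step 2 applies to the fibers of
$\pi$ over periodic points. It gives
\begin{equation}\label{fiber}
J_p=J_q\qquad\text{for all periodic $p$ and $q$ with }\pi(p)=\pi(q).
\end{equation}

On $X_0$ the element $t$ is unipotent, so $\A$ splits over $X_0$ by
Step 3. As before, $j(v,y)=\log|\det\A(v,y)|_{E'_y}|$ is a real
H\"older cocycle over $X_0$, with $j_q=J_q$. Since $N_0N_1=N$, the map
$\pi|_{X_0}$ is a smooth fibration onto $Z$. Each of its fibers is a
finite union of orbits of $N_0\cap N_1$. Let $\nu_z$ be the conditional
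measures of the Haar measure of $X_0$ on these fibers. They depend
smoothly on $z$, and $\rho(v)_*\nu_z=\nu_{\rho(v)z}$. Therefore
$$
\psi(v,x)=\int j(v,y)\,d\nu_{\pi(x)}(y)
$$
is a real H\"older cocycle over all of $X$.

Let $p\in X$ be periodic. Each component of $X_0\cap\pi^{-1}(\pi(p))$
is a nilmanifold preserved by a finite index subgroup.
By~\eqref{fiber}, the functional of $j$ at every periodic point of this
component is $J_p$. Apply Lemma~\ref{growth} to $e^{\pm j}$ on the
component. We get $j(v,y)=J_p(v)+o(|v|)$ for $v$ in the subgroup,
uniformly in $y$. Integration gives $\psi_p=J_p$. Now Step 1 applies
with any hyperbolic $w\in\mathcal K$. This completes the proof of
Theorem~\ref{split}.
\end{proof}

\section{Crossing the walls}

We return to the action $\alpha$.

\begin{proof}[Proof of Theorem~\ref{main}]
If $\alpha(v)$ is Anosov, then no functional of $D\alpha$ at a periodic
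point vanishes at $v$. By Proposition~\ref{periodic}, $v$ is
hyperbolic.

Conversely, let $v$ be hyperbolic and let $\alpha(a)$ be Anosov. We
replace $\alpha$ by the action $(i,j)\mapsto\alpha(ia+jv)$. Then $k=2$,
the walls are lines and the chambers are open sectors. Call a chamber
$\mathcal C$ \emph{good} if there is an invariant H\"older splitting
$TM=E^-\oplus E^+$ with the following property. At every periodic
point, $E^-$ is the sum of the Lyapunov subspaces of the functionals
that are negative on $\mathcal C$, and $E^+$ is the sum of the others.

The stable and unstable bundles of $\alpha(a)$ are H\"older, and they
are invariant under the whole action. So the chamber of $a$ is good.
Every integer vector $b$ in a good chamber is Anosov. Indeed,
Proposition~\ref{periodic} gives
$$
\Lambda_{D\alpha|E^-}(b)<0,\qquad\Lambda_{D\alpha|E^+}(-b)<0,
$$
and Lemma~\ref{growth} turns these inequalities into uniform
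contraction and expansion. It remains to show that a chamber
$\mathcal C'$ adjacent to a good chamber $\mathcal C$ is good.

Let $t$ span a common boundary ray of $\mathcal C$ and $\mathcal C'$.
The functionals on $E^-$ are nonpositive at $t$, and those on $E^+$ are
nonpositive at $-t$. By Proposition~\ref{periodic}, condition (H) holds
for $D\alpha|E^-$ with the vector $t$, and for $D\alpha|E^+$ with the
vector $-t$. Theorem~\ref{split} provides invariant H\"older splittings
$$
E^-=(E^-)'\oplus(E^-)'',\qquad E^+=(E^+)'\oplus(E^+)''.
$$
The functionals that change sign between $\mathcal C$ and $\mathcal C'$
are exactly those that vanish at $t$. Hence the bundles
$(E^-)''\oplus(E^+)'$ and $(E^+)''\oplus(E^-)'$ show that $\mathcal C'$
is good.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{commute}]
Consider the action $(i,j)\mapsto f^ig^j$. Since $g$ is homotopic to an
Anosov diffeomorphism, its linearization is hyperbolic~\cite{Man}. Now
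apply Theorem~\ref{main}.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{coarse}]
Choose an Anosov element in each Weyl chamber. The stable and unstable
bundles of each of them are invariant under the others. So the H\"older
projections onto the stable bundles along the unstable ones commute.
Their joint eigenspaces form an invariant H\"older splitting of $TM$.

By Proposition~\ref{periodic}, the nonzero summands correspond to the
classes of positively proportional functionals of $\rho$. Moreover, at
every periodic point the functionals on the summand $E^\chi$ have the
form $s\chi$, with $s$ in a fixed compact subinterval of $(0,\infty)$.
The growth estimates follow from Lemma~\ref{growth}, applied to
$D\alpha|E^\chi$ and to the positive and negative multiples of $v$.
\end{proof}

\end{document}
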